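\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\End}{\operatorname{End}}

\title[Filiform Lie groups without affine structures]
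{Filiform Lie Groups without Affine Structures\\ in All Large Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{17B30, 22E25, 53C15, 14L30}
\keywords{filiform Lie algebra, affine structure, projective structure,
nilmanifold, Milnor's question}

\begin{document}

\begin{abstract}
We prove that in every sufficiently large dimension there is a filiform
nilpotent Lie group which has a lattice but no left-invariant affine or
projective structure. Filiform counterexamples to Milnor's question were
previously known only in dimensions $10$ to $13$. We also show that solvable
counterexamples exist in every dimension at least $10$.
\end{abstract}
\maketitle

\section{Introduction}

Lie algebras and their modules are complex and finite-dimensional unless
otherwise stated. An \emph{\'etale module} of an $n$-dimensional Lie algebra
$\fg$ is a $\fg$-module $V$ of dimension $n+1$, together with a vector $v$
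such that
\[
 V=\C v\oplus\fg v.
\]
It exists exactly when the simply connected group of $\fg$ acts on $\PP^n$
with an open orbit. If a real Lie group carries a left-invariant flat
projective structure, then its complexified Lie algebra has an \'etale module.
This applies in particular to a left-invariant \emph{affine structure}, that
is, a left-invariant flat torsion-free connection.

Milnor asked in \cite{Milnor} whether every simply connected solvable Lie
group has a complete left-invariant affine structure. This holds for nilpotent
groups of class at most three (\cite{Scheuneman}), but Benoist
(\cite{Benoist}) found a nilpotent counterexample of dimension $11$. Further
examples are due to Burde and Grunewald (\cite{BG}) and to Burde
(\cite{Burde96}). These examples are \emph{filiform}: their nilpotency class is
$n-1$, where $n$ is the dimension. Each is verified by a long computation in a
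fixed dimension. As recorded in \cite{Burde26}, the known ones have
$10\le n\le13$, and it has remained open whether there are counterexamples in
every dimension $n\ge10$.

Our main result gives filiform counterexamples in all but finitely many
dimensions.

\begin{theorem}\label{thm:main}
For every $n\ge10^9$ there is a family $(\ff_\gamma)_{\gamma\in\cE}$ of
$n$-dimensional filiform Lie algebras, defined over $\Q$ and parametrized by a
vector space $\cE$ of dimension at least $n^2/20000$, such that $\ff_\gamma$
has no \'etale module for $\gamma$ in a nonempty Zariski-open subset of $\cE$.

In particular, there is a simply connected real filiform Lie group of
dimension $n$ which has a lattice and has no left-invariant affine or flat
projective structure.
\end{theorem}

A filiform Lie algebra has two generators, so each isomorphism class meets
$\cE$ in dimension at most $2n$. The number of moduli of our examples is
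therefore quadratic in $n$.

\begin{corollary}\label{cor:nil}
For every $n\ge10^9$ there is a compact filiform nilmanifold of dimension $n$
with no complete affine structure. If $n$ is odd, it has no real projective
structure, and hence no affine structure at all.
\end{corollary}

For solvable groups, which are the setting of Milnor's question, a short
argument starting from Burde's $10$-dimensional example covers every
dimension.

\begin{proposition}\label{prop:solvable}
For every $n\ge10$ there is a simply connected solvable Lie group of dimension
$n$ with no left-invariant affine or flat projective structure.
\end{proposition}

\begin{example}\label{ex:two-step}
Let $\ff=\R x\ltimes\fa$, where $\fa$ is nilpotent of class at most two. The
formulas
\[
 \nabla_uu'=\tfrac12[u,u'],\qquad \nabla_xu=[x,u],\qquad \nabla x=0
 \qquad(u,u'\in\fa)
\]
define a left-invariant affine structure. Thus every ideal of codimension one
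in a nilpotent counterexample has class at least three. The algebras of
Theorem~\ref{thm:main} have such an ideal of class exactly three.
\end{example}

Candidates for filiform counterexamples in every dimension $n\ge13$ were
proposed by Burde, Eick and de Graaf in \cite[Section~5]{BEG}; see also the
conjecture in \cite{Burde26}. Our algebras are different, and we do not decide
those conjectures. Nor do we treat nilpotent groups of dimension
$14\le n<10^9$. The bound $10^9$ has not been optimized.

The proof of Theorem~\ref{thm:main} counts parameters instead of classifying
modules. We take $\ff_\gamma=\C x\ltimes\fa$, where the bracket of $\fa$ is
$\omega+\gamma$ and $\omega$ is a fixed pencil of alternating forms of almost
maximal rank. The pencil forces $x$ to act on a nilpotent \'etale module with
one very long Jordan block, and it confines the leading part of the action of
the other generator to the two ends of this block. As in \cite{Benoist}, we
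then pass to leading terms. The two ends impose a system of linear
differential equations on the leading terms of first-order deformations of the
pair (Lie algebra, module). Its symbol is generically injective, so there are
only $O(n)$ such deformations. If the general $\ff_\gamma$ had an \'etale
module, there would be at least $\dim\cE$ of them.

Section~\ref{sec:family} constructs the family, and Section~\ref{sec:modules}
describes its \'etale modules. Section~\ref{sec:deformations} bounds the
deformations and proves Theorem~\ref{thm:main} and Corollary~\ref{cor:nil}.
Proposition~\ref{prop:solvable} is proved in Section~\ref{sec:solvable}.

\section{A family of filiform Lie algebras}\label{sec:family}

Fix $n\ge10^9$ and put $k=\lfloor n/40\rfloor$. Let $m$ be the odd one of the
integers $n-5$ and $n-6$, and put $\kappa=n-m$. Let $\fa$ have basis
$y_0,\dots,y_{n-2}$, with $y_i=0$ for $i>n-2$, and define $Dy_i=y_{i+1}$.
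Write
\[
 \fa_j=\langle y_i:i\ge j\rangle,\qquad
 Z=\fa_{n-3}=\langle y_{n-3},y_{n-2}\rangle .
\]
We let $D$ act on $\Lambda^d\fa$ as a derivation, and we grade $\Lambda^d\fa$
by the sum of the indices. A linear map $\Lambda^d\fa\to\fa$ is
\emph{equivariant} if it commutes with $D$. The description of filiform
brackets by such maps goes back to Vergne (\cite{Vergne}).

Define
\begin{equation}\label{eq:omega}
 \omega(y_i,y_j)=
 \begin{cases}
 (-1)^i\,y_{n-3},& i+j=m,\\
 \frac12(-1)^i(j-i)\,y_{n-2},& i+j=m+1,\\
 0,&\text{otherwise}.
 \end{cases}
\end{equation}
This map is alternating and equivariant, and $\omega(Z,\fa)=0$. For even $n$,
it gives the graded filiform algebra $\mathfrak m_{0,2}(n)$ of
\cite{Millionschikov}.

Let $\cE$ be the space of equivariant maps $\gamma:\Lambda^2\fa\to\fa$ which
vanish in degrees $\ge k$ and satisfy
\begin{equation}\label{eq:jacobi}
 \sum_{\mathrm{cyc}}\omega\bigl(u,\gamma(u',u'')\bigr)=0
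 \qquad(u,u',u''\in\fa).
\end{equation}
For $i+j<k$, equivariance gives $D^{k-i-j}\gamma(y_i,y_j)=0$. Hence
\begin{equation}\label{eq:depth}
 \gamma(y_i,y_j)\in\fa_{i+j+n-1-k}.
\end{equation}
For $\gamma\in\cE$, put $\ff_\gamma=\C x\oplus\fa$, with
\[
 [x,u]=Du,\qquad [u,u']=\omega(u,u')+\gamma(u,u')\qquad(u,u'\in\fa).
\]

\begin{lemma}\label{lem:family}
Each $\ff_\gamma$ is a filiform Lie algebra, and
\begin{equation}\label{eq:brackets}
 [\fa,\fa]\subset\fa_{n-1-k},\qquad [\fa_k,\fa]\subset Z,\qquad [Z,\fa]=0.
\end{equation}
Moreover, $\dim\cE\ge k^2/12-1\ge n^2/20000$.
\end{lemma}

\begin{proof}
The values of $\omega$ and $\gamma$ lie in $\fa_k$, and $\gamma(\fa_k,\fa)=0$.
The values of $\omega$ lie in $Z$. Thus the Jacobi identity on $\fa$ reduces
to \eqref{eq:jacobi}, and $D$ is a derivation. Formulas \eqref{eq:omega} and
\eqref{eq:depth} give \eqref{eq:brackets} and $[\ff_\gamma,\fa_j]=\fa_{j+1}$.
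So $\ff_\gamma$ is filiform.

The equivariant maps $\Lambda^d\fa\to\fa$ which vanish in degrees $\ge k$ are
exactly the maps $\sum_{t\ge0}(\sigma\circ D^t)\,y_{n-2-t}$, where $\sigma$ is
a linear form on $\Lambda^d\fa$ vanishing in those degrees. For $d=2$, they
form a space of dimension $\lfloor k^2/4\rfloor$.

By \eqref{eq:depth}, the left side of \eqref{eq:jacobi} is such a map with
$d=3$. Its values lie in $Z$, so $\sigma\circ D^2=0$. In degrees below $k$,
the space $\Lambda^3\fa$ consists of the alternating polynomials in
$t_1,t_2,t_3$, and $D$ is multiplication by $t_1+t_2+t_3$, which is injective.
Therefore the number of conditions imposed by \eqref{eq:jacobi} is at most
\[
 \dim(\Lambda^3\fa)_{k-1}+\dim(\Lambda^3\fa)_{k-2}
 \le\frac16\binom{k+1}2+\frac16\binom k2=\frac{k^2}6. \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:isotropic}
If $0\ne\lambda\in Z^*$, then every subspace of $\fa$ which is isotropic for
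$\lambda\circ\omega$ has dimension at most $(n+3)/2$.
\end{lemma}

\begin{proof}
The last nonzero antidiagonal of the matrix of $\lambda\circ\omega$ has $m+1$
nonzero entries. So the rank is at least $m+1\ge n-5$, while $\dim\fa=n-1$.
\end{proof}

\section{The structure of \'etale modules}\label{sec:modules}

Throughout this section $\ff=\ff_\gamma$ with $\gamma\in\cE$, and $y=y_0$. We
use the same letter for an element of $\ff$ and for its action on a module.
For all $i\ge0$,
\begin{equation}\label{eq:binomial}
 y_i=\sum_{b=0}^i(-1)^b\binom ib x^{i-b}yx^b .
\end{equation}
Thus $y_i$ is a combination of words of length $i+1$ in $x$ and $y$.

\subsection{Reduction to nilpotent modules}

A module is \emph{nilpotent} if $\ff$ acts on it by nilpotent operators. By
Engel's theorem, words of length $d$ kill a nilpotent module of dimension $d$.

\begin{lemma}\label{lem:nilpotent}
If $\ff$ has an \'etale module, then it has a nilpotent one.
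\end{lemma}

\begin{proof}
Let $(V,v)$ be \'etale. The map $u\mapsto uv$ is injective, so $y_{n-2}$ acts
nontrivially on some generalized weight space $U$ of $\ff$. Twisting by a
character does not change $\C v+\ff v$, so we may assume that $U$ is
nilpotent. Then $\dim U\ge n$.

If $U\ne V$, write $V=U\oplus\C e$ and $v=v'+e$, where $\ff$ acts on $e$ by a
character $\chi$. Since $U=\C v'+\ff v'$, there is $\varphi\in U^*$ with
kernel $\ff U$ and $\varphi(v')=1$. The formulas
\[
 u*w=uw+\chi(u)\varphi(w)e\quad(w\in U),\qquad u*e=0
\]
define a nilpotent module. The map $u\mapsto u*v'=uv$ is injective, and its
image lies in $\ff U\oplus\C e$, which does not contain $v'$. So this module
is \'etale at $v'$.
\end{proof}

From now on $(V,v)$ is a nilpotent \'etale module. Put $V_0=V$ and
$V_{j+1}=\ff V_j$. The product of an ideal of $\ff$ with a submodule is a
submodule. We shall use the following facts.
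\begin{enumerate}
\item[(a)] $\dim V_j\le n+1-j$ for $j\le n+1$, and a submodule of codimension
at most $j$ contains $V_j$. In particular $\dim ZV\le3$, since
$ZV\subset V_{n-2}$.
\item[(b)] The subspace $\fa_jv$ has codimension $j+2$ for $j\le n-1$. Hence
$V_{j+2}\subset\fa_jV$.
\item[(c)] A subquotient of $V$ which is killed by all words of length $j$ has
dimension at most $j+1$.
\end{enumerate}
For (c), note that if the subquotient has dimension $d$, then words of length
$j+(n+1-d)$ kill $V$, whereas $y_{n-2}\ne0$.

\subsection{Products of two elements of $\fa$}

An \'etale module of an abelian Lie algebra is the regular module of a
commutative algebra (see \cite{HT}). The next proof compares $\fa$ with the
associative algebra that it generates in the same way.

\begin{lemma}\label{lem:square}
The submodule $\fa^2V=\fa(\fa V)$ has dimension at most $2n/3$.
\end{lemma}

\begin{proof}
Let $A\subset\End V$ be the span of all nonempty products of elements of
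$\fa$. The subspace $\C v+Av$ is $\fa$-stable and has codimension at most one,
so it contains $\fa V$. Since $v\notin V_1$, we get $\fa V\subset Av$.

Put $S=\{u\in\fa_k:uv\in\fa_k\fa V\}$. For $u,u'\in S$, write $uv=Pv$ and
$u'v=P'v$ with $P,P'\in\fa_kA$. Then
\[
 \omega(u,u')v=[u,u']v=\bigl([u,P']-[u',P]+[P',P]\bigr)v .
\]
Expand the commutators by the Leibniz rule. Each term is a product of at least
two elements of $\fa$, one of which is a bracket. If an entry of this bracket
lies in $\fa_k$, then the bracket lies in $Z$, which commutes with $\fa$.
Otherwise the term has a factor in $\fa_{n-1-k}$ and another in $\fa_k$. It is
then a combination of words of length at least $n+1$, and vanishes. Therefore
\[
 \omega(S,S)\,v\subset\fa ZV.
\]
The nonzero module $ZV$ is generated by $Zv$, and $\fa ZV$ is a proper
submodule of it. So $\omega(S,S)$ lies in a proper subspace of $Z$, and
Lemma~\ref{lem:isotropic} gives $\dim S\le(n+3)/2$. By (a), (b) and
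\eqref{eq:brackets}, the submodule
\[
 L:=\fa_k\fa V+ZV=\fa\,\fa_kV+ZV
\]
has dimension at most $(n+3)/2+(k+2)+3$.

Since $\dim(\fa V/\fa_kV)\le k+1$, we have $x^{k+1}\fa V\subset\fa_kV$. For
$u\in\fa$, every term of
\[
 x^{2k}u=\sum_{i=0}^{2k}\binom{2k}i(D^iu)\,x^{2k-i}
\]
thus maps $\fa V$ into $L$. So the image of $\fa^2V\cap\fa_kV$ in $V/L$ is
killed by $\fa$ and by $x^{2k}$. By (c), it has dimension at most $2k+1$.
Hence
\[
 \dim\fa^2V\le(k+1)+(2k+1)+\dim L\le\frac n2+4k+9\le\frac{2n}3. \qedhere
\]
\end{proof}

\subsection{A long Jordan block}

\begin{lemma}\label{lem:vanishing}
Let $1\le d\le18$. If $a\ge2d+2$, $b\ge0$ and $a+b\ge n-d$, then
$x^ayx^b\fa V=0$.
\end{lemma}

\begin{proof}
Fix $\sigma\ge n-d$, and let $T_j$ be the restriction of $x^{\sigma-j}yx^j$ to
$\fa V$. Let $b$ be the least index with $T_b\ne0$, and suppose that
$a:=\sigma-b\ge2d+2$. Lemma~\ref{lem:square} gives $a<2n/3$, so $b-1\ge k$.

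Put $R=\fa\,\fa_{b-1}V$. By (b), we have
$x^b\fa V\subset V_{b+1}\subset\fa_{b-1}V$, and hence $x^aR\ne0$. So $R$ has
codimension at most $n-a\le b+d$, and $V_{b+d}\subset R$. By
\eqref{eq:brackets},
\[
 R':=\fa R+ZV\subset\fa_{b-1}\fa^2V+ZV.
\]
For $j\ge b+d$ we obtain
\begin{equation}\label{eq:into}
 yx^j\fa V\subset R',\qquad y_j\fa V\subset\fa\,y_jV+ZV\subset R'.
\end{equation}
On the other hand, $x^{\sigma-j}R'=0$ for $j<b+2d$. Indeed, $x^{\sigma-j}$
kills $ZV$ because $\sigma-j\ge3$. The elements of $x^{\sigma-j}\fa_{b-1}$ are
combinations of words of length at least $\sigma-j+b>n-3d$, so they kill
$\fa^2V$ by Lemma~\ref{lem:square}.

Now let $b+d\le i<b+2d$. By \eqref{eq:into}, both $T_i$ and the restriction of
$x^{\sigma-i}y_i$ to $\fa V$ vanish. Formula \eqref{eq:binomial} then gives
\[
 \sum_{j=b}^{b+d-1}(-1)^j\binom ij T_j=0\qquad(b+d\le i<b+2d).
\]
The quotient $\binom ij/\binom ib$ is a polynomial in $i$ of degree exactly
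$j-b$, so the matrix of this system is invertible. Thus $T_b=0$, a
contradiction.
\end{proof}

\begin{proposition}\label{prop:structure}
The operator $x$ has a Jordan block of size $\ell\ge n-10$ on $V$, and
\begin{equation}\label{eq:sparse}
 x^ayx^b=0\qquad\text{if } a\ge38,\quad b\ge2,\quad a+b\ge n-16 .
\end{equation}
\end{proposition}

\begin{proof}
By (b), we have $x^2V\subset\fa V$. So Lemma~\ref{lem:vanishing} with $d=18$
gives \eqref{eq:sparse}. Since $y_{n-2}\ne0$, some $x^ayx^b$ with $a+b=n-2$ is
nonzero. The same lemma with $d=4$ shows that $a\le9$ or $b\le1$. In both
cases $x^{n-11}\ne0$.
\end{proof}

\section{First-order deformations}\label{sec:deformations}

We keep the nilpotent \'etale module $V$ of $\ff_\gamma$. For
$\Delta\in\End V$, define a linear map $\delta:\fa\to\End V$ by
$\delta(y_i)=\delta_i:=(\ad x)^i\Delta$ for $0\le i\le n-2$. Let $\cT$ be the
space of pairs $(\eta,\Delta)\in\cE\times\End V$ such that $x^a\Delta x^b=0$
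for $a+b\ge n$, and
\begin{equation}\label{eq:tangent}
 [y_i,\delta_j]-[y_j,\delta_i]=\eta(y_i,y_j)+\delta([y_i,y_j])
 \qquad(0\le i,j\le n-2)
\end{equation}
as operators on $V$. Most of this section is taken up by the following bound.

\begin{proposition}\label{prop:tangent}
We have $\dim\cT\le8000\,n$.
\end{proposition}

\subsection{The two ends of the Jordan block}

Choose an $x$-stable decomposition $V=W\oplus W'$, where $\dim W'\le11$ and
$W$ has basis $w_j=x^jw_0$, $0\le j<\ell$. Let $p:V\to W$ be the projection,
and put $W_j=\langle w_i:i\ge j\rangle$. Let $w_j^*$ be the coordinate forms,
extended by zero on $W'$, with $w_j^*=0$ for $j<0$. By \eqref{eq:sparse} and
\eqref{eq:binomial},
\begin{equation}\label{eq:middle}
 p\,y_iW_b\subset W_{i+b+\ell-n+16}+W_{\ell-38}\subset W_{i+b+6}+W_{\ell-38}
 \qquad(b\ge2).
\end{equation}

Let $\psi\in V^*$ and $r\le16$. Formulas \eqref{eq:binomial} and
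\eqref{eq:sparse} give
\begin{equation}\label{eq:row}
 \psi(y_iw_j)=(-1)^iQ_r(i)\qquad(i+j=n-r,\ j\ge2),
\end{equation}
where
\[
 Q_r(i)=\sum_{a=0}^{37}(-1)^a\binom ia\psi(x^ayx^{n-r-a}w_0).
\]
The polynomial $Q_r$ is zero for $r\le0$, since words of length $n+1$ vanish.
Let $r(\psi)$ be the least $r\le16$ with $Q_r\ne0$, and put $r(\psi)=17$ if
there is none.

Similarly, let $v'\in V$ and $s\le5$. For $b\ge38$ we have $x^bv'\in W_b$. So
\eqref{eq:binomial} and \eqref{eq:middle} give
\begin{equation}\label{eq:column}
 w_{i+s}^*(y_iv')=P_s(i)\qquad(0\le i+s<\ell-38),
\end{equation}
where
\[
 P_s(i)=\sum_{b=0}^{37}(-1)^b\binom ib w_{s+b}^*(yx^bv').
\]
The polynomial $P_s$ is zero for $s<\ell-n$, since $x^{n-b}yx^b=0$. Let
$s(v')$ be the least $s\le5$ with $P_s\ne0$, and put $s(v')=6$ if there is
none. Thus $r(\psi)\ge1$ and $s(v')\ge-10$. The relation $[x,y_i]=y_{i+1}$
shows that
\begin{equation}\label{eq:increase}
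 r(\psi\circ x)>r(\psi)\ \text{ if }r(\psi)\le16,\qquad
 s(xv')>s(v')\ \text{ if }s(v')\le5 .
\end{equation}

\begin{lemma}\label{lem:ends}
If $\psi(Zv')\ne0$, then $r(\psi)+s(v')\le\kappa$. In particular
$r(\psi)\le16$ and $s(v')\le5$. If $\psi(y_{n-2}v')\ne0$, then
$r(\psi)+s(v')\le\kappa-1$.
\end{lemma}

\begin{proof}
Put $m'=m+1$ if $\psi(y_{n-2}v')\ne0$, and $m'=m$ otherwise. Write $r=r(\psi)$
and $s=s(v')$, and suppose that $r+s>n-m'$. Let $I$ consist of the $23$
consecutive integers starting at $\lfloor n/3\rfloor$, and put $J=m'-I$.

Let $(i,j)\in I\times J$ with $i+j\ge m'$. Then $p\,y_jv'\in W_{j+s}$ by
\eqref{eq:column}, and $\psi(y_iW_{j+s})=0$ by \eqref{eq:row}. The same holds
with $i$ and $j$ exchanged. Hence $\psi([y_i,y_j]v')$ equals
\[
 M_{ij}:=\psi\bigl(y_i(1-p)y_jv'\bigr)-\psi\bigl(y_j(1-p)y_iv'\bigr).
\]
By \eqref{eq:omega}, this number is zero for $i+j>m'$ and nonzero for
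$i+j=m'$. So the matrix $(M_{ij})_{I\times J}$ has rank $23$. But its rank is
at most $2\dim W'\le22$.
\end{proof}

\subsection{Equations for the leading terms}

Let $\cT'\subset\cT$ be defined by $\Delta=p\Delta p$ and
$\Delta W_j\subset W_{j+38}$ for all $j$. On $\cT$ we already have
$p\Delta W_j\subset W_{j-10}$, since $x^{n-j}\Delta x^j=0$. Therefore
\begin{equation}\label{eq:codim}
 \dim\cT/\cT'\le(22+48)(n+1).
\end{equation}
Say that a pair $(\eta,\Delta)$ is homogeneous of degree $g$ if
\[
 \delta_iw_j=c_g(i,j)\,w_{i+j+g},\qquad
 \eta(y_i,y_j)=e_g(i,j)\,y_{i+j+g}.
\]
Here $c_g(i,j)$ is defined for $i+j+g<\ell$, and $e_g(i,j)$ for
$i+j+g\le n-2$. By equivariance, both arrays satisfy the rule
\begin{equation}\label{eq:pascal}
 f(i,j)=f(i+1,j)+f(i,j+1).
\end{equation}
Every element of $\cT'$ is a sum of homogeneous pairs of degrees $g\ge38$. Let
$\gr\cT'$ be the span of the components of least degree of elements of $\cT'$.
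It has the same dimension as $\cT'$.

To an element of $\gr\cT'$ we attach two functions of three integers
$a,i,j\ge40$:
\[
 C(a,i,j)=(-1)^ac_g(i,j),\qquad E(a,i,j)=(-1)^ae_g(i,j),
 \qquad g=n-a-i-j.
\]
They are set equal to zero when $g<38$. By \eqref{eq:pascal}, an array is
determined by its last antidiagonal, and passing from one antidiagonal to the
preceding one is a linear map with one-dimensional kernel. The functions $C$
and $E$ record all but at most $80$ entries of the antidiagonal $i+j=n-g-40$,
which is at most $40$ steps from the last one. Summing over $g$ and the two
arrays, we get
\begin{equation}\label{eq:kernel}
 \dim\ker\bigl(\gr\cT'\to\{(C,E)\}\bigr)\le240(n+1).
\end{equation}

We use variables $i_1,i_2,i_3$ and write $C_{abc}=C(i_a,i_b,i_c)$ for each
permutation $abc$ of $123$. With the same convention, put $E_1=E_{123}$,
$E_2=E_{231}$ and $E_3=E_{312}$. Let $\tau_l$ be the shift $i_l\mapsto i_l+1$.
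By \eqref{eq:pascal}, the operator $\tau_1+\tau_2+\tau_3$ kills all nine
functions $C_{abc}$ and $E_l$.

\begin{lemma}\label{lem:equations}
The following equations hold for $i_1,i_2,i_3\ge50$. First,
\begin{equation}\label{eq:J}
 \sum_l\tau_l^{\kappa}E_l=0,\qquad
 \sum_l(m+1-2i_l)\,\tau_l^{\kappa-1}E_l=0 .
\end{equation}
If $r=r(\psi)\le16$ and $Q=Q_r$, then
\begin{equation}\label{eq:R}
 Q(i_1)\,\tau_1^rC_{123}-Q(i_2)\,\tau_2^rC_{213}
 =(-1)^{n+r}Q(n-r-i_3)\,\tau_3^rE_3 .
\end{equation}
If $s=s(v')\le5$ and $P=P_s$, then
\begin{equation}\label{eq:C}
 P(i_3)\,\tau_3^sC_{123}-P(i_2)\,\tau_2^sC_{132}
 =(-1)^{s}P(n-s-i_1)\,\tau_1^sE_1 .
\end{equation}
\end{lemma}

\begin{proof}
At a given triple, each equation involves only one degree $g$. So it suffices
to treat the component of least degree $g\ge38$ of a pair
$(\eta,\Delta)\in\cT'$. Since $\omega$ is homogeneous, \eqref{eq:jacobi} holds
for each homogeneous component of $\eta$. Its two coordinates in $Z$ are the
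equations \eqref{eq:J}.

Below we use \eqref{eq:tangent} only for $i+j<m$. In that range
$[y_i,y_j]\in\fa_{i+j+n-1-k}$, so the term $\delta([y_i,y_j])$ has too high a
degree to contribute.

For \eqref{eq:R}, put $(i,j,h)=(i_1,i_2,i_3)$, where $i+j+h+g=n-r$. Apply
\eqref{eq:tangent} to $w_h$ and evaluate $\psi$. By the first inclusion in
\eqref{eq:middle}, together with $r\le16$ and $g\ge38$, we have
$\delta_jy_iw_h=\delta_iy_jw_h=0$. Components of degree greater than $g$
contribute nothing, by the minimality of $r$. So \eqref{eq:row} gives
\[
 (-1)^iQ(i)c_g(j,h)-(-1)^jQ(j)c_g(i,h)=(-1)^{i+j+g}Q(i+j+g)e_g(i,j),
\]
which is \eqref{eq:R}.

For \eqref{eq:C}, put $(a,i,j)=(i_1,i_2,i_3)$, where $i+j+g+s=n-a$. Note that
$n-a<\ell-38$. Apply \eqref{eq:tangent} to $v'$ and take the coefficient of
$w_{n-a}$. The terms $y_i\delta_jv'$ and $y_j\delta_iv'$ contribute nothing,
by \eqref{eq:middle} and $s\le5$. Components of degree greater than $g$
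contribute nothing, by the minimality of $s$. So \eqref{eq:column} gives
\[
 P(j)c_g(i,j+s)-P(i)c_g(j,i+s)=P(i+j+g)e_g(i,j),
\]
which is \eqref{eq:C}.
\end{proof}

\subsection{The symbol}

Replace each of the nine functions $f$ by the polynomial
\[
 \sum_{a_1,a_2,a_3\ge0}f(40+a_1,40+a_2,40+a_3)\,
 \frac{\xi_1^{a_1}\xi_2^{a_2}\xi_3^{a_3}}{a_1!\,a_2!\,a_3!},
\]
which has degree at most $n$. Put $\partial_l=\partial/\partial\xi_l$. These
polynomials are killed by $\partial_1+\partial_2+\partial_3$. In an equation
valid for $i_1,i_2,i_3\ge50$, a term $H(i_l)\tau_l^t$ with $t\ge-10$ becomes
the differential operator
\[
 H(\xi_l\partial_l+50)\,\partial_l^{\,t}(\partial_1\partial_2\partial_3)^{10}.
\]
Thus Lemma~\ref{lem:equations} gives linear differential equations with
polynomial coefficients, of order at most $37+16+30=83$. We obtain more
equations by permuting the variables and by taking commutators with
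$\partial_1+\partial_2+\partial_3$.

From now on $\tau_l$ denotes the symbol of $\partial_l$. We drop nonzero
constants and the common factor $(\tau_1\tau_2\tau_3)^{10}$. The principal
symbols of \eqref{eq:J} give
\begin{equation}\label{eq:sJ}
 \sum_l\tau_l^\kappa E_l=0,\qquad\sum_l\xi_l\tau_l^\kappa E_l=0 .
\end{equation}
Put $\alpha=r+\deg Q$ and $\beta=s+\deg P$. Equations \eqref{eq:R} and
\eqref{eq:C}, with their successive commutators, give
\begin{align}
 \xi_1^t\tau_1^\alpha C_{123}-\xi_2^t\tau_2^\alpha C_{213}
 &=(-1)^{n+\alpha}\xi_3^t\tau_3^\alpha E_3 &&(0\le t\le\deg Q),
 \label{eq:sR}\\
 \xi_3^t\tau_3^\beta C_{123}-\xi_2^t\tau_2^\beta C_{132}
 &=(-1)^{\beta}\xi_1^t\tau_1^\beta E_1 &&(0\le t\le\deg P),
 \label{eq:sC}
\end{align}
together with their cyclic permutations. We regard these as linear equations in
nine unknowns over the function field $K$ of
$\{(\xi,\tau)\in\C^6:\tau_1+\tau_2+\tau_3=0\}$.

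\begin{lemma}\label{lem:symbol}
The equations \eqref{eq:sJ}--\eqref{eq:sC} and their cyclic permutations,
taken for all $\psi$ with $r(\psi)\le16$ and all $v'$ with $s(v')\le5$, have
only the zero solution in $K^9$.
\end{lemma}

\begin{proof}
Put $\zeta=(\xi_2-\xi_3,\ \xi_3-\xi_1,\ \xi_1-\xi_2)$. By \eqref{eq:sJ}, there
is $\lambda\in K$ with
\[
 E_l=\lambda\,\zeta_l\,\tau_l^{-\kappa}\qquad(l=1,2,3).
\]
The involution $C_{abc}\mapsto(-1)^{n+1}C_{cba}$ exchanges equations of the
form \eqref{eq:sR} with equations of the form \eqref{eq:sC}, preserving the
exponent and $t$. We use this symmetry in both cases below.

Choose $\psi$ and $v'$ with $\psi(y_{n-2}v')\ne0$. By Lemma~\ref{lem:ends},
they provide equations \eqref{eq:sR} and \eqref{eq:sC} with $r+s\le\kappa-1$.
Put $\epsilon=(-1)^{n+\alpha}$.

\smallskip
\emph{Case 1: $Q$ or $P$ is nonconstant.} By symmetry, assume $\deg Q\ge1$.
Equations \eqref{eq:sR} for $t=0,1$ say that
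$(\tau_1^\alpha C_{123},-\tau_2^\alpha C_{213},-\epsilon\tau_3^\alpha E_3)$ is
proportional to $\zeta$. With their cyclic permutations, they express all
$C_{abc}$ as multiples of $\lambda$. In particular,
\[
 C_{123}=-\epsilon\lambda\zeta_1\tau_1^{-\alpha}\tau_3^{\alpha-\kappa},\qquad
 C_{132}=\epsilon\lambda\zeta_1\tau_1^{-\alpha}\tau_2^{\alpha-\kappa}.
\]
It remains to show that $\lambda=0$. If $\deg Q\ge2$, this follows from
\eqref{eq:sR} with $t=2$, because $\sum_l\xi_l^2\zeta_l\ne0$. Suppose that
$\deg Q=1$, and put $b=\alpha+\beta-\kappa$. Then \eqref{eq:sC} becomes
\[
 \lambda\bigl(\xi_3^t\tau_3^b+\xi_2^t\tau_2^b
 +\epsilon(-1)^\beta\xi_1^t\tau_1^b\bigr)=0\qquad(0\le t\le\deg P).
\]
If $\deg P\ge1$, the equation for $t=1$ gives $\lambda=0$. If $\deg P=0$, then
$b=r+1+s-\kappa\le0$. For $t=0$, the second factor takes the value
$2\pm2^b\ne0$ at $\tau=(-2,1,1)$. So again $\lambda=0$.

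\smallskip
\emph{Case 2: $Q$ and $P$ are constant.} Since $y_{n-2}=[x,y_{n-3}]$, one of
$\psi(xy_{n-3}v')$ and $\psi(y_{n-3}xv')$ is nonzero. By Lemma~\ref{lem:ends}
and \eqref{eq:increase}, either $\psi\circ x$ provides an equation
\eqref{eq:sR} with exponent greater than $\alpha$, or $xv'$ provides an
equation \eqref{eq:sC} with exponent greater than $\beta$. By symmetry, assume
the former, with exponent $\alpha+d$ and $d\ge1$.

The two equations \eqref{eq:sR} with $t=0$, and their cyclic permutations,
again express all $C_{abc}$ as multiples of $\lambda$. In particular,
\[
 C_{123}=\epsilon\,\frac{(-\tau_3)^d-\tau_2^d}{\tau_1^d-\tau_2^d}
 \Bigl(\frac{\tau_3}{\tau_1}\Bigr)^{\alpha}E_3,\qquad
 C_{132}=-\epsilon\,\frac{(-\tau_2)^d-\tau_3^d}{\tau_1^d-\tau_3^d}
 \Bigl(\frac{\tau_2}{\tau_1}\Bigr)^{\alpha}E_2 .
\]
Substitute these in \eqref{eq:sC} with $t=0$. For general $\xi$, the
coefficient of $\lambda$ coming from $C_{123}$ has a pole at $\tau=(1,1,-2)$,
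while those coming from $C_{132}$ and $E_1$ are regular there. Hence
$\lambda=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tangent}]
By Lemma~\ref{lem:symbol}, we can choose nine of the differential equations
and a point $\xi^0$ such that the determinant $\Phi(\tau)$ of their principal
symbols at $\xi^0$ is not divisible by $\tau_1+\tau_2+\tau_3$. It is
homogeneous of degree at most $9\cdot83=747$.

Take a nonzero polynomial solution, and consider the lowest nonzero
homogeneous part of its Taylor expansion at $\xi^0$. This vector of nine
polynomials is killed by the principal parts of the equations, with
coefficients evaluated at $\xi^0$. By Cramer's rule, each of its entries is
killed by $\Phi(\partial)$. Each entry is also killed by
$\partial_1+\partial_2+\partial_3$. The homogeneous polynomials of a given
degree with these two properties are dual to a graded piece of
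$\C[\tau]/(\tau_1+\tau_2+\tau_3,\Phi)$, which has dimension at most $747$.

So the solutions of degree at most $n$ form a space of dimension at most
$9\cdot747\,(n+1)$. With \eqref{eq:codim} and \eqref{eq:kernel}, this gives
\[
 \dim\cT\le(70+240+6723)(n+1)\le8000\,n. \qedhere
\]
\end{proof}

\subsection{Completion of the filiform case}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For a nilpotent matrix $X$ of size $n+1$ in Jordan form, let $\cM_X$ be the
variety of triples $(\gamma,Y,v)$ such that $x\mapsto X$ and
$y_i\mapsto(\ad X)^iY$ define a nilpotent module of $\ff_\gamma$ which is
\'etale at $v$. There are finitely many such $X$. By
Lemma~\ref{lem:nilpotent}, it suffices to show that no projection
$\cM_X\to\cE$ is dominant.

Suppose that one of them is dominant. By generic smoothness, its differential
is surjective at some point $(\gamma,Y,v)$. The equations $X^aYX^b=0$ for
$a+b\ge n$ hold on $\cM_X$, and \eqref{eq:tangent} is the linearization of the
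bracket relations. So the first two components of any tangent vector form an
element of $\cT$. Lemma~\ref{lem:family} and Proposition~\ref{prop:tangent}
now give
\[
 n^2/20000\le\dim\cE\le\dim\cT\le8000\,n,
\]
which is false for $n\ge10^9$.

The space $\cE$ is defined over $\Q$, so its rational points are Zariski
dense. Hence some rational $\ff_\gamma$ has no \'etale module. The simply
connected group of its real form has no left-invariant affine or flat
projective structure, and it has a lattice by Malcev's criterion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nil}]
Let $F$ be a group given by Theorem~\ref{thm:main}, and let $\Gamma\subset F$
be a lattice. By \cite{FGH}, a compact complete affine manifold with nilpotent
fundamental group is the quotient, by a lattice, of a simply connected
nilpotent Lie group with a left-invariant affine structure. Since $\Gamma$
determines $F$, the manifold $\Gamma\backslash F$ has no complete affine
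structure. The second assertion follows from Benoist's theorem
(\cite{BenoistProj}) that every projective structure on a compact filiform
nilmanifold of odd dimension comes from a left-invariant one.
\end{proof}

\section{The solvable case}\label{sec:solvable}

We use the following result of Burde (\cite{Burde96}; see also
\cite[Section~4]{BM}): there is a real filiform Lie algebra $\fh$ of dimension
$10$ whose complexification has no faithful module of dimension less than
$12$.

\begin{proof}[Proof of Proposition~\ref{prop:solvable}]
Put $d=n-10$ and choose a nonzero character $\chi$ of $\fh$. Let
$\fg=\fh\ltimes\R^d$, where $\R^d$ is abelian with basis $u_1,\dots,u_d$ and
\[
 [h,u_i]=2^i\chi(h)\,u_i\qquad(h\in\fh).
\]
Let $V$ be a faithful module of $\fg_\C$, and decompose it into generalized
weight spaces $V^\nu$ of $\fh_\C$. The center of $\fh_\C$ is a line contained
in every nonzero ideal. So $\fh_\C$ acts faithfully on some $V^\nu$, and this
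space has dimension at least $12$.

For each $i$, choose a weight $\nu_i$ with $u_iV^{\nu_i}\ne0$, and join
$\nu_i$ to the weight $\nu_i+2^i\chi$ by an edge. No nonempty signed sum of
distinct powers of $2$ is zero, so these $d$ edges contain no cycle. Hence
there are at least $d+1$ weights, and $\dim V\ge12+d=n+2$. An \'etale module
is faithful and has dimension $n+1$, so $\fg_\C$ has none.
\end{proof}

\end{document}
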